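\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Path}{\textsc{Path}}
\newcommand{\Over}{\textsc{Overtake}}
\newcommand{\Dec}{\textsc{Decode}}

\title{Distance Oracles for Planar Graphs with Linear Space\\ Independent of the Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Le [SODA'23] constructed $(1+\eps)$-approximate distance oracles for planar graphs whose space and query time are both subpolynomial in $1/\eps$. These oracles need $\Omega(n\log n)$ words. The known linear-space approximate oracles have query time at least quadratic in $1/\eps$. For exact distances, linear space has given only query time $n^{1/2+\delta}$, due to Nussbaum [WADS'11] and Mozes and Sommer [SODA'12].

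We show that for every fixed $\delta>0$ and \emph{every} $\eps$, there is a $(1+\eps)$-approximate oracle with $O(n)$ space and $O(\eps^{-\delta})$ query time. The constant in the space bound does not depend on $\eps$. When $1/\eps=n^{o(1)}$, the query time can be made $\eps^{-o(1)}$ in the same space. The main ingredient is an \emph{exact} oracle for weighted planar digraphs with $O(n)$ space and $O(n^{\delta})$ query time. We also show that polynomial query time is necessary for linear-space exact oracles that answer by adding up stored path lengths.
\end{abstract}

\section{Introduction}

A \emph{$(1+\eps)$-approximate distance oracle} for an edge-weighted graph $G=(V,E,w)$ receives two vertices $u,v$ and returns a value between $d_G(u,v)$ and $(1+\eps)d_G(u,v)$. For undirected planar graphs, Thorup~\cite{Thorup04} and Klein~\cite{Klein02} achieved $O(\eps^{-1}n\log n)$ space and $O(1/\eps)$ query time. Later work has pursued two goals.

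The first is linear space. Kawarabayashi, Klein, and Sommer~\cite{KKS11} reached it with query time $O(\eps^{-2}\log^2n)$. Le and Wulff-Nilsen~\cite{LW21} removed the dependency of the query time on $n$, but paid $\eps^{-2}$ in both space and time. The second goal is a mild dependency on $\eps$. Kawarabayashi, Sommer, and Thorup~\cite{KST13} made it nearly linear in the space-query product, and Le~\cite{Le23} made it subpolynomial. Both use $\Omega(n\log n)$ space; see Table~\ref{tab}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
Space & Query time & Reference\\\hline
$O(\eps^{-1}n\log n)$ & $O(\eps^{-1})$ & \cite{Thorup04,Klein02}\\\hline
$O(n)$ & $O(\eps^{-2}\log^2 n)$ & \cite{KKS11}\\\hline
$O(\eps^{-2}n)$ & $O(\eps^{-2})$ & \cite{LW21}\\\hline
$O(n\log n\,(\log^{2+o(1)}(1/\eps)+\log^*n))$ & $\eps^{-o(1)}$ & \cite{Le23}\\\hline
$O(n\log n\,(\eps^{-o(1)}+\log^*n))$ & $\log^{2+o(1)}(1/\eps)$ & \cite{Le23}\\\hline
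$O(n)$, for all $\eps$ & $O(\eps^{-\delta})$, any fixed $\delta>0$ & Theorem~\ref{thm:main}(1)\\\hline
$O(n)$, for $1/\eps=n^{o(1)}$ & $\eps^{-o(1)}$ & Theorem~\ref{thm:main}(1)\\\hline
$O(n+n\eps^{-o(1)}/\log n)$ & $\log^{2+o(1)}(1/\eps)$ & Theorem~\ref{thm:main}(2)\\\hline
\end{tabular}
\caption{$(1+\eps)$-approximate oracles for undirected planar graphs. Space is in words.}\label{tab}
\end{table}

In this work we meet both goals, with a space bound that does not depend on $\eps$ at all. We use the word RAM with word size $\omega=\Omega(\log(n/\eps))$, so that a word can hold a vertex name and the significant digits of an answer. Weights and answers are floating-point numbers of $O(1)$ words, and the ratio between weights is arbitrary.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected planar graph with $n$ vertices and positive edge weights, and let $\eps\in(0,1)$. In expected time $n\,\poly(\log n,1/\eps)$ we can construct a $(1+\eps)$-approximate distance oracle that has:
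\begin{itemize}
\item[(1)] $O(n)$ space and $O(\eps^{-\delta})$ query time, for any fixed $\delta>0$; or
\item[(2)] $O(n+n\eps^{-o(1)}/\log n)$ space and $\log^{2+o(1)}(1/\eps)$ query time.
\end{itemize}
More precisely, the space in (1) is $O(n)+C_\delta\, n\log(2/\eps)/\omega$, where the first constant is absolute and $C_\delta$ depends only on $\delta$.
\end{theorem}

Letting $\delta$ tend to $0$ slowly in (1) gives query time $\eps^{-o(1)}$ in $O(n)$ space whenever $1/\eps=n^{o(1)}$. For unrestricted $\eps$, it gives query time $\eps^{-o(1)}$ in $O(n\cdot s(1/\eps))$ space, where $s$ is any function tending to infinity. Thus both regimes of~\cite{Le23} are improved.

Item (1) is our main result. For polynomially small $\eps$ it includes exact queries in graphs with polynomial weights, so it requires progress on exact oracles. There, the best query time known in linear space is $O(n^{1/2+\delta})$~\cite{Nussbaum11,MS12}. We remove the $1/2$, even for digraphs.

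\begin{theorem}\label{thm:exact}
Fix $\delta>0$. For an $n$-vertex planar digraph with integer weights in $[0,W]$, $W\ge1$, we can construct in polynomial time an exact distance oracle that takes $O(n)$ words of $\Theta(\log(nW))$ bits and has $O(n^{\delta})$ query time.
\end{theorem}

One would like linear space together with subpolynomial query time also for $\eps=n^{-\Theta(1)}$. We do not achieve this. It is impossible for oracles that, like the one in Theorem~\ref{thm:exact}, obtain their answer by adding the stored lengths of consecutive paths.

\begin{theorem}\label{thm:lower}
For infinitely many $n$ there is an undirected $n$-vertex planar graph $G$, with integer weights at most $n$, that has the following property. Let $F\supseteq E(G)$ be a set of vertex pairs, each weighted by at least its distance, and let $h\ge2$. If paths of at most $h$ pairs of $F$ realize all distances within a factor $1+n^{-2}$, then $|F|=\Omega(n\log n/\log h)$. In particular, $|F|=O(n)$ forces $h=n^{\Omega(1)}$.
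\end{theorem}

Whether this barrier holds for arbitrary data structures remains open. We have not optimized $C_\delta$, which is at least exponential in $1/\delta$.

\subsection{Previous and Our Techniques}

The fastest compact exact oracles use planar Voronoi diagrams, introduced to the area by Cabello~\cite{Cabello19}. Gawrychowski, Mozes, Weimann, and Wulff-Nilsen~\cite{GMWW18} locate a vertex in a diagram by comparing it with \emph{Voronoi vertices}, the faces where three cells meet. Charalampopoulos et al.~\cite{CGMW19} apply this recursively along a hierarchy of separators, and Long and Pettie~\cite{LP21} reduce the branching of the recursion to two.

Suppose the hierarchy has a constant ratio $b$ between levels. Then it has $\Theta(\log n)$ levels, each with $\Theta(n)$ distances and $\Theta(n)$ Voronoi vertices. Linear space leaves $O(1)$ \emph{bits} for each of these items. At the same time, the query may branch only $b^{\delta}$ ways per level. We reconcile these demands with three ideas.

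First, we store complete distance tables, the dense distance graphs of~\cite{FR06}, at only $O(1)$ levels. We show that a small sample of a shortest path tree then suffices to navigate it near its root.

Second, we do not store Voronoi vertices. We store a coarse position of each one in the Euler tour of a tree, and recompute the vertex during the query by following its three shortest paths through the hierarchy. The positions are monotone, so they cost $O(1)$ bits each. At depth $i$ they leave $b^{O(i)}$ possibilities, which $O(i\log b)$ recursive tests resolve. Tests become exponentially cheaper with depth, so the total cost converges. Boneh et al.~\cite{BGMPW25} and Mozes and Prigan~\cite{MP26} search for Voronoi vertices in order to speed up \emph{preprocessing}, and our three-site test (Lemma~\ref{lm:test}) is a relative of the test in~\cite{MP26}. Their recursive search loses a polylogarithmic factor per level, which we cannot afford.

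Third, point location normally takes $\log n$ tests. We run most of them in coarse diagrams further down the hierarchy, where they are cheap. Altogether the query branches $O(\log b)$ ways per level.

To pass from exact to approximate oracles we follow the outline of~\cite{Le23}: sparse covers~\cite{KST13}, approximate distance patterns~\cite{LP19,FMW21} with pointers between them, and exact oracles on graphs of size $\poly(1/\eps)$. We combine it with the nets and the spread reduction of~\cite{LW21}. Two changes make this reduction lossless. Packing the pointers into words removes the $\log^*n$ term of~\cite{Le23}. Counting light edges fractionally makes the small graphs have total size $O(n)$ over all scales. Item (2) of Theorem~\ref{thm:main} is this reduction applied to the oracle of~\cite{LP21}.

\subsection{Related Work}

Long and Pettie~\cite{LP21} give exact oracles with $n^{1+o(1)}$ space and $\log^{2+o(1)}n$ query time, or $n\log^{2+o(1)}n$ space and $n^{o(1)}$ query time. Mozes and Prigan~\cite{MP26} recently showed how to construct them in $n^{1+o(1)}$ time. Query time $n^{\delta}$ was previously obtained in $n\log^{O(1/\delta)}n$ space~\cite{CGMW19}. With $O(n\log\log n)$ space, Mozes and Sommer~\cite{MS12} obtain query time $\tilde O(\sqrt n)$.

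\section{Preliminaries}

\paragraph{Tours, sectors, and medians.} Let $H$ be a plane triangulation, possibly with parallel edges, and let $T$ be a rooted spanning tree of $H$. A \emph{dart} is an oriented edge. A \emph{corner} is a vertex together with an incident face. A walk around $T$, starting at a corner of the root, meets every corner and every dart once: it follows each dart of $T$, and crosses each other dart next to its tail. We call this cyclic sequence the \emph{tour} of $T$. The relative order of some corners and darts depends only on the root paths to their vertices and tails.

The two darts of a non-tree edge $e$ cut the tour into two intervals. These contain the corners on the two sides of the fundamental cycle of $e$. The three corners of a face $y$ cut the tour into three open intervals, the \emph{sectors} of $y$, one for each edge. The sector of a tree edge has no corners. The sector of a non-tree edge contains the corners that its fundamental cycle separates from $y$.

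The duals of the non-tree edges form a spanning tree of the faces. Attach each corner to its face as a leaf. The result is the \emph{cotree}, a plane tree whose leaves appear in tour order. Three distinct corners have a \emph{median} in the cotree. It is a face, and none of its sectors contains two of the three corners.

\paragraph{Elimination.} Suppose that some corners cut the tour into closed arcs, and that an unknown corner lies in one of $M\ge3$ \emph{live} arcs. In one \emph{round}, we choose three of the cutting corners that split the live arcs into three groups of size at least $\lfloor M/3\rfloor$. We find their median and the sector that contains the unknown corner. This sector is disjoint from one of the groups, which we discard. After $O(\log M)$ rounds at most two live arcs remain.

\paragraph{Separators.} We use two classical results.
\begin{lemma}[\cite{LT80,Miller86}]\label{lm:sep}
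(a) From a planar graph with $M$ vertices one can delete $O(M/\sqrt t)$ vertices so that every component has at most $t$ vertices. (b) Consider a $2$-connected plane graph with $M$ vertices and faces of bounded size. Give the faces weights that sum to $1$ and are each at most $2/3$. Then some simple cycle of length $O(\sqrt M)$ has weight at most $2/3$ on each side.
\end{lemma}

\paragraph{Compact data structures.} A bit vector of length $m$ with rank and select takes $O(m)$ bits. So does an ordered tree with $m$ nodes that supports navigation, lowest common ancestors, and rank and select of leaves~\cite{NS14}. A nondecreasing sequence of $m$ integers in $[0,k]$ takes $O(m\log(2+k/m))$ bits with random access~\cite{Elias74}. Each structure uses $O(1)$ further words. In Section~\ref{sec:exact}, polylogarithmic time per operation suffices.

\section{Exact Distance Oracles with Linear Space: Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

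By standard transformations, which add edges of zero or very large weight, we assume that $G$ is a simple triangulation of bounded degree in which every dart has a weight. We make shortest paths unique as in~\cite{TV12}. Take an integer function $\varphi$ on darts, with $|\varphi|=O(n)$, that changes sign under reversal and sums to $1$ clockwise around each inner face. Replace each weight $w$ by the lexicographic triple $(w,1,\varphi)$, packed into one integer. Every simple cycle has nonzero $\varphi$-sum. Hence weights are now positive, and shortest paths are unique in every subgraph.

In this section a word has $\Theta(\log(nW))$ bits. We fix a large integer $b$ and a small $\gamma>0$, both chosen at the end. The notation $O(\cdot)$ hides absolute constants, while $O_b(\cdot)$ may depend on $b$ and $\gamma$. A vertex counts as its own ancestor unless we say ``proper''.

Sections~\ref{sec:terr}--\ref{sec:guides} describe what is stored. Sections~\ref{sec:decode} and~\ref{sec:query} give the query algorithm, and Section~\ref{sec:analysis} the analysis.

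\subsection{Territories}\label{sec:terr}

A \emph{piece} is a set of faces that is connected in the dual. Its \emph{holes} are the dual components of its complement. A hole and its complement are both connected, so each hole is bounded by a simple cycle. We identify a set $X$ of faces with the subgraph formed by their edges, and write $d_X$ for distances in it. The \emph{boundary} $\partial X$ consists of the vertices incident both to a face in $X$ and to a face outside $X$. Let $k_j=b^{j/2}$, and let $L$ be the least integer such that $G$ has at most $b^L$ faces.

We need a variant of the usual recursive $r$-division~\cite{FR06,KMS13} in which the pieces are connected in the dual.

\begin{lemma}\label{lm:pieces}
There are nested partitions of the faces into pieces, one for each level $j=0,\dots,L$, with a single piece at level $L$. For $j<L$, level $j$ has $O(n/b^j)$ pieces. Each has at most $b^j$ faces, $O(k_j)$ boundary edges, and $O(1)$ holes. Every piece contains $O(b)$ pieces of the next lower level.
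\end{lemma}
\begin{proof}
Consider a piece with $f$ weighted faces, none having more than half of the weight. We claim that it splits along $O(\sqrt f)$ edges into two pieces, each with at least a tenth of the weight. Its dual has maximum degree $3$. If no bridge gives such a split, then some $2$-edge-connected component has less than a tenth of the weight beyond each incident bridge. This component is not a single vertex. So it is $2$-connected, and has at most one bridge at each vertex. Move the weight beyond each bridge to that vertex, and apply Lemma~\ref{lm:sep}(b) to the plane dual of the component, with its edges subdivided. A simple cycle there is a cut with two connected sides. This proves the claim.

Now let $R$ be a piece of level $j+1$ with $f$ faces. Let the potential of a piece be its number of holes plus $1/k_j$ times its number of boundary edges. First split $R$ with unit weights until all parts have at most $b^j$ faces. This creates $O(1+f/b^j)$ parts and adds $O(f/b^j)$ potential. Then split any part whose potential exceeds a large absolute constant, charging each boundary edge and each hole to an adjacent face. Each side gets potential at most its share plus $O(1)$, so the number of these splits is linear in the total potential. By induction $R$ had potential $O(\sqrt b)$. It therefore gets $O(f/b^j+\sqrt b)=O(b)$ parts. The numbers $N_j$ of pieces satisfy $N_j=O(n/b^j+\sqrt b\,N_{j+1})$ and $N_{L-1}=O(n/b^{L-1})$. For large $b$ this gives $N_j=O(n/b^j)$.
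\end{proof}

Set
\[
D=\lceil\gamma L\rceil,\qquad \Delta=\lceil\log\log n\rceil,\qquad \sigma=b^{10(D+\Delta)}\ge\log n .
\]
We write $\tau$ for time bounds of the form $\sigma^{O(1)}$. The multiples of $D$, and $L$, are the \emph{special} levels. Let $j_0$ be the least multiple of $D$ with $k_{j_0}\ge\sigma^{10}$. If $j_0\ge L$, Dijkstra's algorithm answers queries in time $\tau$. So assume $j_0<L$.

A \emph{territory of level $j<L$} is a piece of level $j$ or, if $j\ge j_0$, a hole of such a piece. It is \emph{large} if $j\ge j_0$ and \emph{small} otherwise. A small territory has $\sigma^{O(1)}$ faces. Every territory is connected in the dual and has $O(1)$ holes of its own. Each territory is partitioned into $O(b)$ \emph{children}:
\begin{itemize}
\item The children of a large piece of level $j$ are its pieces of level $j-1$.
\item Let $X$ be a hole of a piece $R$ of level $j$, and let $R^+\supseteq R$ be the piece of level $j+1$. The children of $X$ are the pieces of level $j$ in $R^+\cap X$, and the holes of $R^+$ that lie in $X$.
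\item A small territory is its own only child.
\end{itemize}
The \emph{height} of a territory of level $j$ is $j$ for a piece and $2L-j$ for a hole. The children of a large territory have smaller height than it has. The child that contains a given face can be found in time $\tau$ by walking along the hierarchy.

Let $X$ be large and of level $j$. Its descendants at depth $i$ partition it. Let $P_i(X)$ be the union of their boundaries, so that $\partial X\subseteq P_1(X)\subseteq P_2(X)\subseteq\cdots$. A path with no inner vertex in $P_i(X)$ lies in one descendant at depth $i$. Let $\widehat X$ be the triangulation obtained by filling each hole of $X$ with a fixed zigzag of dummy edges. No path may use these edges, and $\widehat X$ has bounded degree. There are at most $b^{2i}$ descendants at depth $i$, all of level at most $j+i$. Hence
\begin{equation}\label{eq:count}
\text{$\widehat X$ has at most $b^{3i}k_j$ corners at vertices of $P_i(X)$.}
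\end{equation}

We also partition $X$ into territories of special levels, called its \emph{tiles}. Let $j^-$ be the largest special level that is at most $j-\Delta$. Let $j^+$ be the smallest special level that is at least $\min(j+\Delta,L)$. If $X$ is a piece, its tiles are its pieces of level $j^-$. If $X$ is a hole of $R$, let $Q\supseteq R$ be the piece of level $j^+$. The tiles are then the pieces of level $j^-$ in $Q\cap X$, and the holes of $Q$ that lie in $X$. Tiles have smaller height than $X$. The \emph{skeleton} $P(X)$ is the union of their boundaries. It contains $P_\Delta(X)$. Since $j^+-j^-\le2(D+\Delta)$, it has at most $\sigma k_j$ vertices, which lie on at most $\sigma$ boundary cycles.

For every territory $Z$ of a special level we store a \emph{table}. For each pair $x,x'\in\partial Z$, it holds the length, number of edges, first edge, and last edge of the shortest $x$-to-$x'$ path in $Z$. It also holds the position of $x'$ in the tour of the shortest path tree of $Z$ rooted at $x$.

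\subsection{Sampled Shortest Path Trees}\label{sec:trees}

Every pair $(X,s)$, with $X$ large and $s\in\partial X$, owns the following \emph{stored trees}. There are at most $\sigma$ of them.
\begin{itemize}
\item The shortest path tree $T(X,s)$ of $X$ rooted at $s$, viewed as a spanning tree of $\widehat X$.
\item A \emph{Voronoi tree} for each large descendant $Y$ of $X$ at a depth $t\in[1,\Delta]$, and each hole $h$ of $Y$. In $\widehat Y$, replace the filling of $h$ by an \emph{apex}. Join it to each vertex $x$ on the cycle bounding $h$, called a \emph{site}, by an edge of weight $d_X(s,x)$. The Voronoi tree is the shortest path tree from the apex. Ties are broken by a priority order on the sites, in which larger weights come first. Thus every site is a child of the apex.
\end{itemize}
For a stored tree in a territory $Y$, a \emph{$P_i$-corner} is a corner at a vertex of $P_i(Y)$. A \emph{gate} is the first or last corner, in the tour, of a non-root vertex of $P_1(Y)$.

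\begin{lemma}\label{lm:local}
A stored tree $T$ in a territory $Y$ of level $j$ can be represented in $O(k_j/\sigma^3)$ words, in addition to the tables and $O(\sigma k_j)$ words that depend only on $Y$. The following then take time $\tau$.
\begin{itemize}
\item[(a)] Given $p\in P(Y)$, find its distance from the root, its depth, and its lowest proper ancestor in $P_i(Y)$ for any $i\le\Delta$. Given also a depth, find the two consecutive skeleton ancestors of $p$ that enclose this depth, and the tile containing the path between them.
\item[(b)] Rank and select, in tour order, for the $P_i$-corners ($i\le\Delta$) and for the gates. A rank may be asked at any corner of a skeleton vertex.
\end{itemize}
\end{lemma}
\begin{proof}
The boundary cycles of the tiles form a graph of bounded degree with at most $\sigma$ components. Partition it into connected \emph{blocks} of at most $\sigma^{10}$ vertices. Since $k_j\ge\sigma^{10}$, we need only $M=O(k_j/\sigma^9)$ blocks. This partition depends only on $Y$.

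Restrict the tour to the corners of skeleton vertices. Call two blocks adjacent if they contain consecutive corners of the restricted tour. The parts of the tour that join different skeleton vertices cross neither each other nor any edge of a block. So this graph on the blocks is planar. By Lemma~\ref{lm:sep}(a), deleting $O(M/\sigma^5)$ blocks leaves components of at most $\sigma^{10}$ blocks. Call each component, and each deleted block, a \emph{cluster}. A \emph{run} is a maximal part of the restricted tour inside one cluster, where the tour is cut at its start. Every change of cluster involves a corner of a deleted block. Hence there are $O(M\sigma^5)=O(k_j/\sigma^4)$ runs.

Let $\pi(p)$ be the lowest proper ancestor of $p$ that is a skeleton vertex or the apex. If a run visits $p$ but not $\pi(p)$, then the entire run lies strictly below $\pi(p)$. So a run has at most one such vertex $\pi(p)$, which we call its \emph{head}. We store the following.
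\begin{itemize}
\item The cluster of each block, and the blocks and runs of each cluster.
\item For each run, its first corner, its length, its head, and the ranks in (b) at its start.
\item For each head, its distance, depth, site (in a Voronoi tree), and lowest proper ancestor in each $P_i(Y)$. We also store its $2^l$-th ancestor among the heads, for all $l$.
\end{itemize}
This is $O(1)$ words per block and $O(\log n)$ words per run, so $O(k_j/\sigma^3)$ in total.

We now show how to rebuild a cluster in time $\tau$. Unless $\pi(p)$ is the apex, the path of $T$ from $\pi(p)$ to $p$ lies in one tile, so it is a table entry. For $p$ in the cluster, $\pi(p)$ is in the cluster or is the head of one of its runs. Run Dijkstra's algorithm on the cluster and these heads, with table entries as edges. Start from the known distances of the heads, and of the root or the sites if present. In a Voronoi tree the weights of the sites come from the representation of $T(X,s)$, and ties are broken by priority. This gives exact distances on the cluster.

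The vertex $\pi(p)$ is the farthest one from the root whose table entry to $p$ is tight. The first and last edges of these entries tell us where the tour leaves and enters each vertex. The stored positions order the siblings that leave $\pi(p)$ by the same edge. So we can replay each run from its first corner. Vertices outside the cluster do not interfere, because the run ends before it reaches one.

Part (b) follows by binary search over the runs and rebuilding one cluster. For (a), follow $\pi$ inside the cluster of $p$ until a head or the root is reached, and use the data stored there. To reach a given depth, jump to the highest ancestor that is a head and is deeper than the given depth. Then follow $\pi$ inside its cluster.
\end{proof}

We represent the shortest path in $X$ from $s\in\partial X$ to $z$ by a \emph{certificate}. It consists of a chain $X=X_0,X_1,\dots,X_q$ of successive children containing $z$, with $X_q$ small. It also holds the last vertex $x_i\in\partial X_i$ of the path for each $i\ge1$, and we put $x_0=s$. The part of the path from $x_i$ on lies in $X_i$.

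\begin{lemma}\label{lm:order}
Given a certificate, we can find the length of the path and its $m$-th vertex in time $\tau$. Given certificates for two paths from $s$, we can decide in time $\tau$ whether one contains the other. In the same time we can compare, in the tour of $T(X,s)$, any corners or darts at their ends.
\end{lemma}
\begin{proof}
Find the segment from $x_i$ to $x_{i+1}$, or from $x_q$ to $z$, that contains position $m$. If the segment lies in a small territory, use Dijkstra's algorithm. Otherwise, Lemma~\ref{lm:local}(a) narrows the position to a shortest path between two boundary vertices of a tile, and we repeat in that tile. The height drops each time. The last common vertex of two paths is found by binary search on $m$. The rotation of the edges at that vertex gives the order.
\end{proof}

\subsection{Guides}\label{sec:guides}

We \emph{mark} some corners of each stored tree. In $T(X,s)$ we mark all gates. In a Voronoi tree at depth $t$, we mark every $b^{4(t-1)}$-th corner of the apex. A \emph{branch face} is the median of three marks. The \emph{guide} is the subtree of the cotree spanned by the marks and the corners of the branch faces, with nodes of degree two suppressed. Its size is linear in the number of marks.

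We store the shape of the guide, and which of its leaves are marks. This lets us find the node that is the median of three marks, and see which marks lie in each of its sectors. We cannot afford to store which face of $G$ the node is. We store a short hint instead.

Let $T$ be a stored tree in a territory $Y$ of level $j$. For a corner $\kappa$, let $r_i(\kappa)$ be the number of $P_i$-corners up to and including $\kappa$. The \emph{window} of $\kappa$ is
\[
\mathrm{win}(\kappa)=\sum_{i=1}^{\Delta}\big\lfloor r_i(\kappa)/b^{4i}\big\rfloor .
\]
It is nondecreasing along the tour, and is $O(k_j)$ by~\eqref{eq:count}.

\begin{lemma}\label{lm:window}
Let $\kappa$ be a corner at a vertex $z$ of $Y$, and let $i\le\Delta$. From $\mathrm{win}(\kappa)$ we can compute in time $\tau$ a list $\Lambda_i(\kappa)$ of at most $2b^{4i}$ vertices that contains the lowest ancestor of $z$ in $P_i(Y)$.
\end{lemma}
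\begin{proof}
All the summands are nondecreasing, so their sum determines each of them. We find them by binary search over the $P_\Delta$-corners. This leaves $b^{4i}$ possible values of $r_i(\kappa)$. Let $x$ be the vertex of the $P_i$-corner of rank $r_i(\kappa)$. The desired ancestor is $x$, unless the tour leaves the subtree of $x$ between that corner and $\kappa$. In that case it is the lowest proper ancestor of $x$ in $P_i(Y)$. We list both vertices for each possible value.
\end{proof}

We store the windows of all leaves of the guide, as a nondecreasing sequence. Let the \emph{color} of a vertex be its lowest ancestor in $P_1(Y)$. For each corner $\kappa$ of each branch face $y$, we store the index in $\Lambda_1(\kappa)$ of the color of its vertex. There are three cases.
\begin{itemize}
\item If $y$ has a vertex in $P_1(Y)$, then $O(1)$ more bits identify $y$, since degrees are bounded.
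\item Otherwise, if its three colors are distinct, $y$ is \emph{regular}. We store which child of $Y$ contains it.
\item Otherwise $y$ is \emph{exceptional}. We store it explicitly in a separate list.
\end{itemize}
Apart from its windows, a branch face that is not exceptional costs $O(\log b)$ bits.

\begin{lemma}\label{lm:exceptional}
In a Voronoi tree, the vertices of a branch face descend from three distinct sites. In particular no branch face is exceptional. In $T(X,s)$ there are $O_b(1)$ exceptional faces.
\end{lemma}
\begin{proof}
In a Voronoi tree, a face at the apex has one apex corner and one non-tree edge, so it is not a branch face. Hence each edge of a branch face is a non-tree edge whose fundamental cycle has marks on both sides. Such a cycle passes through the apex, so the ends of the edge have different sites.

In $T(X,s)$ each color class is a subtree. Let $K$ be obtained from $\widehat X$ by contracting the classes. Its vertices are covered by the $O(b)$ boundary cycles of the children of $X$. Each cycle lies in one biconnected component of $K$. Root the tree of biconnected components at one that contains such a cycle. A component that contains none of the cycles has a vertex not shared with its parent, and thus has a child that contains one. So $K$ has $O(b)$ biconnected components.

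An exceptional face has no marked corner. So it has a non-tree edge $e$, with both ends of the same color $x$, whose fundamental cycle has gates on both sides. This cycle lies in class $x$. Therefore each component of $K-x$ lies entirely on one side of it. The face of a gate contains a tree edge with two different colors, and hence a vertex outside class $x$. It follows that $x$ is a cut vertex of $K$. It also follows that the way $e$ splits the gates is determined by a set of components of $K-x$. So there are $2^{O(b)}$ such splits. Each split is induced by one edge of the compressed subtree spanned by the gates, and so accounts for at most two branch faces.
\end{proof}

\subsection{Decoding a Branch Face}\label{sec:decode}

The query algorithm consists of three mutually recursive procedures. Here $s,a\in\partial X$.
\begin{itemize}
\item $\Path(X,s,z)$ returns a certificate of the shortest $s$-to-$z$ path in $X$.
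\item $\Over(X,s,a,v,\theta)$ returns the first vertex $z$ on the shortest $a$-to-$v$ path in $X$ with
\begin{equation}\label{eq:over}
d_X(s,z)<d_X(a,z)+\theta ,
\end{equation}
together with its position, or reports that there is none. If~\eqref{eq:over} holds at a vertex of the path, it holds at all later ones.
\item \Dec{} receives a node of a guide and returns its branch face.
\end{itemize}
In a small territory, the first two use Dijkstra's algorithm. This subsection gives \Dec.

Let $x_1,x_2,x_3\in\partial Y$ have additive weights and a priority order. The \emph{cell} $V_l$ consists of the vertices $z$ for which $x_l$ minimizes its weight plus $d_Y(x_l,z)$, with ties broken by priority. Each $V_l$ is closed under taking ancestors in $T(Y,x_l)$. A \emph{meeting face} is a face of $\widehat Y$ whose vertices lie in $V_1,V_2,V_3$ in clockwise order.

\begin{lemma}\label{lm:test}
There is at most one meeting face. Suppose that there is one, $y$, and that $Y$ is large. Given any face $y'$ of $\widehat Y$, we can decide whether $y'=y$, and otherwise which sector of $y'$ in $T(Y,x_1)$ contains the corners of $y$. This takes time $\tau$ and $O(1)$ calls to \Path{} and \Over{} in $Y$. The same holds for $x_2$ and $x_3$.
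\end{lemma}
\begin{proof}
Write $T_l=T(Y,x_l)$. An \emph{exit} is a dart from $V_1$ to another cell. Its \emph{type} is $2$ or $3$, according to that cell. The three cells are disjoint and connected. By planarity, the exits of each type are therefore consecutive among all exits, in the cyclic order of the tour of $T_1$. The $V_1$-corner of a meeting face lies between two successive exits of different types. The orientation of the face determines which type comes first, say type $2$. So this corner $\kappa$ is the unique transition from type $2$ to type $3$, and $y$ is unique.

It suffices to decide, for each non-tree edge $e$ of $y'$, on which side of its fundamental cycle $y$ lies. If $y$ is in none of the sectors, then $y=y'$. All comparisons below use \Path{} and Lemma~\ref{lm:order}. The cell of a vertex is found by three calls to \Path.

If both ends of $e$ are in $V_1$, the cycle avoids $V_2$. Then $y$ is on the same side as $x_2$.

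Otherwise, for each dart $d$ of $e$, follow $T_1$ from $x_1$ to the tail of $d$, and then follow $d$. Let $\mathrm{ex}(d)$ be the first exit on this walk. Two calls to \Over, with sources $x_2$ and $x_3$, find it. Between $\mathrm{ex}(d)$ and $d$ the tour has no corner of $V_1$. If the two darts give the same exit, the cycle avoids $V_1$, and $y$ is on the same side as $x_1$. If they give different exits, we need only decide in which of the two intervals between the exits $\kappa$ lies. When their types differ, it is the interval that leads from type $2$ to type $3$.

Suppose that both have type $2$; type $3$ is symmetric. Join their tails in $T_1$ and their heads in $T_2$. This gives a simple cycle $\Gamma$ inside $V_1\cup V_2$. Since $V_3$ is connected, $y$ is on the same side of $\Gamma$ as $x_3$.

Let $l\in\{1,2\}$, and let $z$ be a vertex whose root path in $T_l$ avoids $V_{3-l}$. This path can meet $\Gamma$ only in the part of $\Gamma$ taken from $T_l$. So the side of a corner at $z$ corresponds to its position in the tour of $T_l$, relative to the two darts that leave $V_l$ along $\Gamma$. This applies to $\kappa$ with $l=1$. It also applies to $z=x_3$, if $x_l$ is the better of $x_1,x_2$ at $x_3$. Indeed, $x_l$ is then the better of the two along its whole path to $x_3$. We thus compute the side of $x_3$, and from it the position of $\kappa$.
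\end{proof}

\paragraph{The procedure \Dec.} Only regular faces need work. Let $y$ be a regular branch face of a stored tree $T$ in $Y$. Let $\kappa_1,\kappa_2,\kappa_3$ be its corners in clockwise order, and let $y_1,y_2,y_3$ be their vertices. For $i\ge1$, let $Y_i$ be the descendant of $Y$ at depth $i$ that contains $y$. Let $x^i_l\in\partial Y_i$ be the lowest ancestor of $y_l$ in $P_i(Y)$. Weight $x_l^i$ by its distance from the root of $T$. In a Voronoi tree it inherits the priority of its site. In the other case, larger weights have priority.

The three paths of $T$ from $x_l^i$ to $y_l$ lie in $Y_i$ and are shortest paths there. They are disjoint, because their colors differ. Each lies in the cell of its first vertex. In a Voronoi tree this is immediate. In the other case, a competitor that ties at a vertex of the path is an ancestor of that vertex, by uniqueness of shortest paths. It is then a proper ancestor of $x_l^i$, and has smaller weight. Hence $y$ is the meeting face of $x^i_1,x^i_2,x^i_3$ in $Y_i$.

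An \emph{instance at depth $i$} is a descendant $Z$ of $Y$ at depth $i$, with three distinct weighted vertices $x_1,x_2,x_3\in\partial Z$. The instance just described is the \emph{true} one. The stored hint and Lemma~\ref{lm:local} give the true instance at depth $1$. If $Z$ is small, we solve the instance with Dijkstra's algorithm. Otherwise we proceed as follows.

\begin{description}
\item[Step 1.] For each $l$, let $\Lambda=\Lambda_{i+1}(\kappa_l)\cap P_1(Z)$ if $i<\Delta$, and let $\Lambda=P_1(Z)$ otherwise. The gates of the vertices of $\Lambda$ cut the tour of $T(Z,x_l)$ into arcs. Run the elimination on these arcs, looking for the corner of the meeting face in $V_l$. Each round finds a median in the guide of $T(Z,x_l)$, calls \Dec{} on it, and applies Lemma~\ref{lm:test}. If the median is the meeting face, return it. When $\Lambda=P_1(Z)$, the live arcs are kept as $O(\log n)$ intervals of ranks.
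\item[Step 2.] For each $l$, collect $O(1)$ \emph{candidates}: $x_l$, the vertices at the ends of the surviving arcs, and the lowest proper ancestors of these vertices in $\Lambda\cup\{x_l\}$. The ancestors are read from the nesting of the gates if $i<\Delta$, and from Lemma~\ref{lm:local}(a) otherwise. A candidate $x$ gets the weight of $x_l$ plus $d_Z(x_l,x)$.
\item[Step 3.] Recurse on every triple of distinct candidates, one for each $l$, in every child of $Z$ that has all three on its boundary. Use \Path{} to check whether a returned face is the meeting face of $x_1,x_2,x_3$ in $Z$. Return that face if there is one, and fail otherwise.
\end{description}

Degrees are bounded, so Step 3 creates $O(1)$ instances. In the true instance, $x_l^{i+1}$ is the lowest ancestor of $y_l$ in $P_1(Z)$ in the tree $T(Z,x_l)$. It belongs to $\Lambda$ by Lemma~\ref{lm:window}. An arc containing $\kappa_l$ survives. So $x_l^{i+1}$ is a candidate, by the argument in the proof of that lemma. Hence the true instance at depth $i+1$ is created, and by induction $y$ is returned.

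In other instances the tests may give meaningless answers. This does no harm. Every call has valid arguments, we discard some group in every round, and every result is checked.

\subsection{Answering a Query}\label{sec:query}

We describe $\Path(X,s,z)$ and $\Over(X,s,a,v,\theta)$ together, for a large $X$. In \Over, $z$ denotes the unknown answer.

\paragraph{Step 1: finding a chain.} We fix successive children $X_1,\dots,X_\Delta$ of $X$ that contain $z$. For \Path, take those that contain a fixed face of $X$ at $z$.

For \Over, return $a$ if it satisfies~\eqref{eq:over}. Otherwise call $\Path(X,a,v)$. Lemma~\ref{lm:local} lets us access the vertices of $P_\Delta(X)$ on this path and test~\eqref{eq:over} at them. By binary search, find the last such vertex $p$ that violates~\eqref{eq:over}. If $p=v$, there is no answer. Otherwise let $v'$ be the next vertex of $P_\Delta(X)$ on the path, or $v$ if there is none. The subpath from $p$ to $v'$ contains $z$, if $z$ exists. It lies in one descendant at depth $\Delta$, which we take as $X_\Delta$.

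Let $a_t$ be the lowest ancestor of $p$ in $P_t(X)$, in the tree $T(X,a)$. The subpath $\rho_t$ from $a_t$ to $v'$ is a shortest path in $X_t$. Say that $x\in\partial X_t$ \emph{captures} a vertex $u$ of $\rho_t$ if
\[
d_X(s,x)+d_{X_t}(x,u)<d_X(a,u)+\theta .
\]
The first vertex that $x$ captures is found by one call to \Over{} in $X_t$. Every captured vertex satisfies~\eqref{eq:over}.

In both procedures we finish at once if $X_\Delta$ is small. Lemma~\ref{lm:local} gives $d_X(s,\cdot)$ on $\partial X_\Delta$, and Dijkstra's algorithm extends it to $X_\Delta$. So assume that $X_\Delta$ is large.

\paragraph{Step 2: shrinking a list.} Let $x_t\in\partial X_t$ be the lowest ancestor of $z$ in $P_t(X)$, in the tree $T(X,s)$. For $t=\Delta,\dots,1$ we keep a list of vertices of $\partial X_t$ that contains $x_t$. The first list is all of $\partial X_\Delta$, kept implicitly.

For each hole $h$ of $X_t$, consider the Voronoi tree of $(X,s)$ for $X_t$ and $h$. Its marks cut its tour into arcs. An arc is live if one of its sites is in the list. Run the elimination, using Lemma~\ref{lm:sector} below. If $x_t$ lies on $h$, then $z$ descends from the site $x_t$ in this tree. All corners of $z$ then lie in the arc of $x_t$, so this arc survives.

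The sites of the surviving arcs, over all holes, form a list of size $O(b^{4(t-1)})$ that contains $x_t$. If $t>1$, replace each by its lowest ancestor in $P_{t-1}(X)$ in $T(X,s)$, and keep those that lie in $\partial X_{t-1}$. The new list contains $x_{t-1}$. Thus depth $\Delta$ takes $O(\log n)$ rounds, and each depth $t<\Delta$ takes $O(t\log b)$ rounds.

\begin{lemma}\label{lm:sector}
Suppose that $x_t$ lies on $h$, and let $y$ be a branch face of the Voronoi tree. We can find a sector of $y$ that contains a corner of $z$, using time $\tau$ and $O(1)$ calls to the three procedures in $X_t$.
\end{lemma}
\begin{proof}
Decode $y$. The stored colors and Lemma~\ref{lm:local}(a) give the three sites of its vertices. Calls to \Path{} give the three \emph{rays}, that is, the tree paths from these sites to $y$. The rays, their apex edges, and the edges of $y$ form the three cycles that bound the sectors.

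First let $u$ be a known vertex. We use the test of~\cite{GMWW18}. Find the best of the three sites for $u$, say $x$. The site $x$ is best along its whole path to $u$, so this path avoids the other two rays. If $u$ is on the ray of $x$, both adjacent sectors contain a corner of $u$. Otherwise the path leaves that ray once, to the left or to the right, and stays in the sector on that side. Lemma~\ref{lm:order} distinguishes these cases, with the tour of $T(X_t,x)$ started inside $h$. For \Path, take $u=z$.

For \Over, let $z'$ be the first vertex of $\rho_t$ captured by one of the three sites. It does not precede $z$. The site $x_t$ captures $z$ and all later vertices. On a ray, the site of the ray is at least as good as $x_t$. So every vertex of $\rho_t$ from $z$ on that lies on a ray is captured by the site of that ray. Therefore the part of $\rho_t$ from $z$ up to, but excluding, $z'$ avoids the rays.

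If $z'$ does not exist, apply the test to $u=v'$. If $z'$ has a predecessor on $\rho_t$ that is not on a ray, apply the test to this predecessor. Its sector contains a corner of $z'$, and also the corners of $z$ if $z\ne z'$. In the remaining case $z=z'$, and we take $u=z'$.
\end{proof}

\paragraph{Step 3: recursing.} We are left with $O(1)$ vertices $x\in\partial X_1$, one of which is $x_1$. For \Path, call $\Path(X_1,x,z)$ for each of them. Minimize $d_X(s,x)+d_{X_1}(x,z)$, preferring larger $d_X(s,x)$. This identifies $x_1$ and gives the certificate. For \Over, return the first vertex of $\rho_1$ captured by any of them. This is $z$, because $x_1$ captures $z$ and no earlier vertex satisfies~\eqref{eq:over}. If $z$ does not exist, nothing is captured.

\paragraph{A distance query.} Given $u$ and $v$, let $R$ be a piece of level $j_0$ that contains $u$. Dijkstra's algorithm on $R$ and the tables of its holes gives $d_G(u,\cdot)$ on $R$, in time $\tau$. If $v$ is not in $R$, it lies in a hole $X$ of $R$. Then $d_G(u,v)=\min_{s\in\partial X}\{d_G(u,s)+d_X(s,v)\}$, which takes $\sigma^{O(1)}$ calls to \Path.

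\subsection{Query Time and Space Analysis}\label{sec:analysis}

\paragraph{Query time.} Let $Q(m)\ge\tau$ bound the time of all three procedures in territories of height at most $m$. Recall that $\log n\le2^\Delta$.

A call to \Dec{} creates $2^{O(i)}$ instances at depth $i\ge1$. By Lemma~\ref{lm:window}, each runs $O(i\log b)$ rounds if $i<\Delta$. Otherwise it runs $O(\log n)=O(2^i)$ rounds. A call to \Path{} or \Over{} runs $O(2^t\log b)$ rounds at depth $t\ge1$. A round at depth $i$ makes $O(1)$ calls at height at most $m-i$. The only call that does not lower the height is the single call from \Over{} to \Path. Thus, for an absolute constant $c$,
\[
Q(m)\le\tau+\log b\sum_{i=1}^{m}c^i\,Q(m-i).
\]
By induction, $Q(m)\le2\tau(4c\log b)^m$. Heights are at most $2L$, and $\sigma=O_b(n^{10\gamma}\log^{O(\log b)}n)$. So a query takes time
\[
O_b\!\left(n^{O(\gamma+\log\log b/\log b)}\log^{O(\log b)}n\right).
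\]
This is $O_b(n^\delta)$ when $\gamma$ is small enough and $b$ is large enough.

\paragraph{Space.} The graph and the hierarchy take $O(n)$ words. The tables take $O(n)$ words per special level, so $O(n/\gamma)$ words in total. The shared data of Lemma~\ref{lm:local} take $O(n\sigma/k_j)=O(n/\sigma)$ words at each level $j\ge j_0$.

Level $j$ has $O(n/k_j)$ pairs $(X,s)$. Each owns at most $\sigma$ trees, in territories of level at most $j+\Delta$. The representations of Lemma~\ref{lm:local}, the $O(1)$ further words per guide, and the exceptional faces take $O_b(k_j/\sigma)$ words per pair. This is $O_b(n/\sigma)$ words per level. There are $O(\log n)=O(\sigma)$ levels, so all of the above take $O_b(n)$ words.

It remains to count the bits in the guides of a pair. The guide of $T(X,s)$ has $O(b^3k_j)$ nodes, and its windows are $O(k_j)$. So it takes $O_b(k_j)$ bits. There are $O(b^{2t})$ Voronoi trees at depth $t$. The guide of each has $O(1+k_{j+t}/b^{4(t-1)})$ nodes, and its windows are $O(k_{j+t})$. Apart from $O(1)$ words, it therefore takes $O(k_{j+t}\,t\log b/b^{4(t-1)})$ bits. The sum over all Voronoi trees is
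\[
\sum_{t\ge1}O\!\left(b^{2t}\cdot\frac{k_j\,b^{t/2}}{b^{4(t-1)}}\cdot t\log b\right)=O_b(k_j).
\]
So the guides take $O_b(n)$ bits per level, and $O_b(n)$ words in total. Everything we store can be computed directly in polynomial time. This proves Theorem~\ref{thm:exact}.\qed

\section{Distance Oracles with Additive Stretch}\label{sec:additive}

From now on graphs are undirected. Let $\xi\le1/2$ be a power of two. Let $\lambda=c\,\xi^{-16}$ for a large integer constant $c$. Assume that planar graphs with $N\le\lambda$ edges and integer weights at most $\lambda/\xi$ have exact oracles with $NS$ bits and query time $Q\ge1$.

We first bound the number of approximate distance patterns, in the spirit of~\cite{LP19,Le23}. The \emph{pattern} of a vertex $x$ with respect to a vertex set $\Pi$ is the vector $(d(x,\pi))_{\pi\in\Pi}$. Below, $D$ denotes a rational bound on the diameter, and edge weights are rational.

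\begin{lemma}\label{lm:pattern}
Let $\Pi$ be a set of $O(1/\xi)$ vertices in a planar graph of diameter at most $D$. A set of vertices whose patterns are pairwise more than $\xi D$ apart in $\ell_\infty$ has size $O(\xi^{-8})$.
\end{lemma}
\begin{proof}
For $\pi\in\Pi$ and $0\le i\le1/\xi$, attach to $\pi$ a pendant vertex at distance $2D-i\xi D$. It lies in the ball of radius $2D$ around $x$ exactly when $d(x,\pi)\le i\xi D$. So the balls around the given vertices have distinct traces on the $O(\xi^{-2})$ pendant vertices. Balls in planar graphs have VC-dimension at most $4$~\cite{CEV07}, and the weighted case follows by subdividing edges. The Sauer--Shelah lemma gives the bound.
\end{proof}

\begin{lemma}\label{lm:additive}
Let $H$ be a planar graph with at most $n$ vertices, whose diameter and edge weights are at most $D$. Let $U$ be a nonempty set of terminals. Give each terminal mass $1$, give each edge $e$ mass $\min\{1,\lambda w(e)/(\xi D)\}$, and let $\mu$ be the total mass. There is an oracle for distances between terminals with error $\pm O(\xi D)$ and query time $O(Q)$. It takes $O(\mu)$ words plus $O(\mu S)$ bits, and is constructed in time $|V(H)|\,\poly(\log n,1/\xi)$.
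\end{lemma}
\begin{proof}
\emph{Construction.} Take a shortest path tree of $H$, and triangulate $H$ with dummy edges. Charge each terminal and each real edge to one incident triangle. The duals of the non-tree edges form a tree of degree at most $3$, whose nodes have mass at most $6$. Partition it into $O(1+\mu/\lambda)$ connected \emph{parts}, each with mass at most $\lambda$ and at most three outgoing edges. To do so, cut greedily by mass, and then isolate the branching nodes of the subtree spanned by the cut edges.

The \emph{cycles} of a part $p$ are the fundamental cycles of its outgoing edges. Each is covered by two shortest paths. So there is a set $\Pi_p$ of $O(1/\xi)$ portals such that every vertex on these cycles is within $\xi D$ of a portal. Define
\[
f_p(x,x')=\min_{\pi\in\Pi_p}\{d_H(x,\pi)+d_H(\pi,x')\}.
\]
This is at least $d_H(x,x')$. It is at most $d_H(x,x')+2\xi D$ if a shortest $x$-to-$x'$ path meets a cycle of $p$.

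Build a centroid decomposition of the tree of parts. For each part $p$, choose a set $A_p$ of \emph{representatives} among the terminals of $p$. We require that the pattern of every terminal of $p$, with respect to $\Pi_p$, is within $O(\xi D)$ of the pattern of its representative. Choose $B_p$ in the same way among the terminals of $p$ and of all its centroid descendants. By Lemma~\ref{lm:pattern}, a greedy choice gives sets of size $O(\xi^{-8})$. We store the following.
\begin{itemize}
\item For each terminal, its part $p$ and its representative in $A_p$.
\item For each part $p$, each centroid ancestor $m$ of $p$ (including $p$), and each $x\in A_p$, the index of the representative of $x$ in $B_m$. These indices are packed into words.
\item For each part $m$, the values of $f_m$ on $B_m\times B_m$.
\item For each part $p$, an exact oracle for the following graph $H_p$. Take the real edges charged to $p$, round their weights down to multiples of $\xi D/\lambda$, and contract the edges that become zero. Each terminal of $p$ stores its vertex in $H_p$.
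\end{itemize}
If $\mu\le\lambda$, we use one part and store only the last item.

\emph{Query.} Let $u,v$ be terminals of parts $p,q$, with representatives $u'\in A_p$ and $v'\in A_q$. Let $m$ be the lowest common centroid ancestor of $p$ and $q$. Look up $f_m$ at the representatives of $u'$ and $v'$ in $B_m$. If $p=q$, take the minimum of this value and $d_{H_p}(u,v)$.

Suppose $p\ne q$. Every path from a terminal of $p$ to a terminal of $q$ meets a cycle of $p$, a cycle of $q$, and a cycle of $m$. Hence, up to $O(\xi D)$ at each step,
\[
d_H(u,v)\approx f_p(u,v)\approx f_p(u',v)\approx f_q(u',v)\approx f_q(u',v')\approx f_m(u',v'),
\]
and the last term is within $O(\xi D)$ of the value looked up.

If $p=q$, the value looked up is $f_p(u,v)\pm O(\xi D)$. This handles a shortest path that meets a cycle of $p$. A path from $u$ that avoids these cycles uses only edges charged to $p$. Rounding lowers the total weight of those edges by at most $\xi D/\lambda$ times their mass, which is at most $\xi D$. So the minimum is correct up to $O(\xi D)$.

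\emph{Space and construction time.} A part has $O(\log n)$ centroid ancestors, and an index has $O(\log(1/\xi))$ bits. So the indices of a part take $O(\xi^{-8}\log(1/\xi))$ words. Its table takes $O(\lambda)$ words. Over all parts this is $O(\mu)$ words. Every edge that remains in $H_p$ has mass $1$, so the exact oracles take $O(\mu S)$ bits. During the construction we take all patterns and values of $f_m$ from a $(1+\xi)$-approximate oracle~\cite{Thorup04}, and use the threshold $3\xi D$ in the greedy choice. This adds $O(\xi D)$ error and gives the stated time.
\end{proof}

\section{Distance Oracles with Multiplicative Stretch: Proof of Theorem~\ref{thm:main}}

It suffices to estimate distances within a factor $1\pm O(\eps)$, since we can then scale the answer up and rescale $\eps$. Let $K$ and $Z$ be the least powers of two with $K\ge\max\{16,1/\eps\}$ and $Z\ge nK$. We use Lemma~\ref{lm:additive} with $\xi=K^{-2}$.

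\begin{lemma}\label{lm:spread}
Let $G'$ be a connected planar graph with $n'\le n$ vertices and integer weights in $[1,Z^4]$. It has an oracle with relative error $O(\eps)$ and query time $O(Q)$, which takes $O(n')$ words plus $O(n'S)$ bits.
\end{lemma}
\begin{proof}
Let $N_{-1}=V(G')$. For $i\ge0$, let $N_i$ be a maximal subset of $N_{i-1}$ with pairwise distances at least $K^i$. There are $O(\log n)$ relevant scales $i$. Link each point of $N_{i-1}$ to a nearest point of $N_i$. The ancestor $u_i\in N_i$ of a vertex $u$ is then within $2K^i$ of $u$.

Call a point of $N_i$ \emph{active} if another point of $N_i$ is within $2K^{i+2}$ of it. An active point that belongs to $N_{i+3}$ has such a neighbor outside $N_{i+3}$. These neighbors are distinct, because $K^{i+3}>4K^{i+2}$. So scale $i$ has at most $2(|N_i|-|N_{i+3}|)$ active points, and all scales together have at most $6n'$.

At each scale $i$ we take a sparse cover~\cite{BLT07,LW21}. This is a family of induced subgraphs, each of diameter at most $D_i=\beta K^{i+2}$ for an integer constant $\beta$. Every ball of radius $2K^{i+2}$ lies in one of them, and every vertex lies in $O(1)$ of them. In each subgraph that contains an active point, delete the edges heavier than $D_i$. Then apply Lemma~\ref{lm:additive}, with the active points as terminals.

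An edge $e$ has mass only at scales with $D_i\ge w(e)$. There its mass is $\min\{1,K^{O(1)}w(e)/D_i\}$, in each of $O(1)$ subgraphs. These values sum to $O(1)$ over all $i$. Hence the total mass is $O(n')$, which gives the space bound for these oracles.

To find ancestors, order the vertices by a depth-first traversal of the links. For each scale, keep a bit vector of length $n'$ that marks the first descendant of every active point. If $u_i$ is active, a constant-time rank query at the position of $u$ identifies it. Together the vectors take $O(n'\log n)$ bits, which is $O(n')$ words. We also store the $2$-approximate oracle of~\cite{LW21}, which has $O(n')$ space and $O(1)$ query time.

Given $u\ne v$, choose $i$ so that the $2$-approximation lies in $[K^{i+1},K^{i+2})$. Then $K^{i+1}/2\le d(u,v)<K^{i+2}$. So $0<d(u_i,v_i)\le2K^{i+2}$. Both $u_i$ and $v_i$ are therefore active, and some subgraph of the cover preserves their distance. We return the least estimate among the $O(1)$ subgraphs that contain both. The error is $O(K^i+\xi D_i)=O(\eps\,d(u,v))$.
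\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We reduce to Lemma~\ref{lm:spread} by contraction, as in~\cite{KST13,LW21}. Assume that $G$ is connected. For an integer $j$, let $\mathcal C_j$ be the partition of $V$ into the components formed by edges of weight less than $Z^j$. Obtain $G_j$ by contracting each member of $\mathcal C_{j-1}$. Then delete loops, all edges of weight at least $Z^{j+2}$, and isolated vertices. Each edge appears in at most three graphs $G_j$, so they have total size $O(n)$. Round the weights of $G_j$ up to multiples of $Z^{j-2}$, and apply Lemma~\ref{lm:spread} to each component.

For $u\ne v$, let $j$ be the largest index such that $\mathcal C_j$ separates them. Then $Z^j\le d_G(u,v)<Z^{j+2}$. Deleting the heavy edges does not affect this distance. Contraction lowers it by at most $nZ^{j-1}\le\eps\,d_G(u,v)$. So it suffices to query $G_j$.

The distinct members of all $\mathcal C_j$ form a laminar family, and hence a tree with $O(n)$ nodes. The lowest common ancestor of $u$ and $v$ gives $j$. The member of $\mathcal C_{j-1}$ that contains $u$ is one or two steps below it, and a level ancestor query finds it in $O(1)$ time. A node is a vertex of at most three graphs $G_j$, as determined by its lightest outgoing edge. It stores its name in each of them.

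The oracle takes $O(n)$ words plus $O(nS)$ bits, and has query time $O(Q)$. Nets are computed in expected near-linear time~\cite{EHS20}, and sparse covers in linear time~\cite{LW21}. So the expected construction time is $n\,\poly(\log n,1/\eps)$.

The exact oracles are built on graphs whose sizes and weights are $(2/\eps)^{O(1)}$. Their words therefore need only $O(\log(2/\eps))$ bits. Theorem~\ref{thm:exact}, applied with a small constant multiple of $\delta$, gives $S\le C_\delta\log(2/\eps)$ and $Q=O(\eps^{-\delta})$. This proves (1). The oracle of~\cite{LP21}, with $N^{1+o(1)}$ space and $\log^{2+o(1)}N$ query time on graphs of size $N$, gives $S=\eps^{-o(1)}$ and $Q=\log^{2+o(1)}(1/\eps)$. This proves (2).
\end{proof}

\section{A Barrier for Linear Space: Proof of Theorem~\ref{thm:lower}}

The shortest paths below are the consistent digital segments of Christ, P\'alv\"olgyi, and Stojakovi\'c~\cite{CPS12}. Let $k$ be a power of two. For $0\le x<k$, let $\mathrm{rev}(x)$ be the number obtained by reversing the $\log k$ bits of $x$. The vertices are the integer points $(x,y)$ with $0\le x\le k$ and $0\le y\le2k$. Join $(x,y)$ to $(x+1,y)$ with weight $k^2$, and to $(x+1,y+1)$ with weight $k^2+\mathrm{rev}(x)$. The graph is planar, and $n=\Theta(k^2)$. Distances are integers below $n^2$, so $F$ must realize them exactly.

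Fix $\ell\le k/2$. Choose a start $(x_0,y_0)\in[0,k/2)\times[0,k)$ and a threshold $\theta\in[0,k)$, all uniformly among integers. Walk $\ell$ steps to the right, and climb in column $x$ exactly when $\mathrm{rev}(x)<\theta$. This is the unique shortest path between its ends. Indeed, a path that ever moves left has at least two extra edges and is longer. Among the other paths, ours climbs in the cheapest columns.

Consider a fixed pair of $F$ that spans $\ell'$ columns, where $1\le\ell'\le\ell$. We bound the probability that both of its ends lie on the path. There are at most $\ell$ suitable values of $x_0$. The $\ell'$ columns contain an aligned dyadic interval of length at least $\ell'/4$. Its reversals form a full residue class in $[0,k)$, with modulus at most $4k/\ell'$. The number of climbs between the two ends is fixed, so there are at most $4k/\ell'$ suitable values of $\theta$. Finally, $x_0$ and $\theta$ determine $y_0$. So the probability is at most $8\ell/(\ell'k^2)$, and the pair covers at most $8\ell/k^2$ edges of the path in expectation.

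The path is covered by at most $h$ pairs. Those that span at most $\ell/(2h)$ columns cover at most half of it. Hence $F$ has at least $k^2/16$ pairs whose span lies in $(\ell/(2h),\ell]$. These ranges are disjoint for $\ell=2h,(2h)^2,\dots\le k/2$. Together with $|F|\ge|E(G)|$, this gives $|F|=\Omega(n\log n/\log h)$.\qed

\begin{thebibliography}{99}\small
\bibitem{BGMPW25} I.~Boneh, S.~Golan, S.~Mozes, D.~Prigan, and O.~Weimann. Faster construction of a planar distance oracle with $\tilde O(1)$ query time. ICALP, 2025.
\bibitem{BLT07} C.~Busch, R.~LaFortune, and S.~Tirthapura. Improved sparse covers for graphs excluding a fixed minor. PODC, 2007.
\bibitem{Cabello19} S.~Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. \emph{ACM Trans. Algorithms}, 2019.
\bibitem{CGMW19} P.~Charalampopoulos, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Almost optimal distance oracles for planar graphs. STOC, 2019.
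\bibitem{CEV07} V.~Chepoi, B.~Estellon, and Y.~Vax\`es. Covering planar graphs with a fixed number of balls. \emph{Discrete Comput. Geom.}, 2007.
\bibitem{CPS12} T.~Christ, D.~P\'alv\"olgyi, and M.~Stojakovi\'c. Consistent digital line segments. \emph{Discrete Comput. Geom.}, 2012.
\bibitem{Elias74} P.~Elias. Efficient storage and retrieval by content and address of static files. \emph{J. ACM}, 1974.
\bibitem{EHS20} D.~Eppstein, S.~Har-Peled, and A.~Sidiropoulos. Approximate greedy clustering and distance selection for graph metrics. \emph{J. Comput. Geom.}, 2020.
\bibitem{FR06} J.~Fakcharoenphol and S.~Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. Syst. Sci.}, 2006.
\bibitem{FMW21} V.~Fredslund-Hansen, S.~Mozes, and C.~Wulff-Nilsen. Truly subquadratic exact distance oracles with constant query time for planar graphs. ISAAC, 2021.
\bibitem{GMWW18} P.~Gawrychowski, S.~Mozes, O.~Weimann, and C.~Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. SODA, 2018.
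\bibitem{KKS11} K.~Kawarabayashi, P.~N. Klein, and C.~Sommer. Linear-space approximate distance oracles for planar, bounded-genus and minor-free graphs. ICALP, 2011.
\bibitem{KST13} K.~Kawarabayashi, C.~Sommer, and M.~Thorup. More compact oracles for approximate distances in undirected planar graphs. SODA, 2013.
\bibitem{Klein02} P.~N. Klein. Preprocessing an undirected planar network to enable fast approximate distance queries. SODA, 2002.
\bibitem{KMS13} P.~N. Klein, S.~Mozes, and C.~Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC, 2013.
\bibitem{Le23} H.~Le. Approximate distance oracles for planar graphs with subpolynomial error dependency. SODA, 2023. arXiv:2207.05659.
\bibitem{LW21} H.~Le and C.~Wulff-Nilsen. Optimal approximate distance oracle for planar graphs. FOCS, 2021.
\bibitem{LP19} J.~Li and M.~Parter. Planar diameter via metric compression. STOC, 2019.
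\bibitem{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.}, 1980.
\bibitem{LP21} Y.~Long and S.~Pettie. Planar distance oracles with better time-space tradeoffs. SODA, 2021.
\bibitem{Miller86} G.~L. Miller. Finding small simple cycle separators for 2-connected planar graphs. \emph{J. Comput. Syst. Sci.}, 1986.
\bibitem{MP26} S.~Mozes and D.~Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.
\bibitem{MS12} S.~Mozes and C.~Sommer. Exact distance oracles for planar graphs. SODA, 2012.
\bibitem{NS14} G.~Navarro and K.~Sadakane. Fully functional static and dynamic succinct trees. \emph{ACM Trans. Algorithms}, 2014.
\bibitem{Nussbaum11} Y.~Nussbaum. Improved distance queries in planar graphs. WADS, 2011.
\bibitem{TV12} R.~Tewari and N.~V. Vinodchandran. Green's theorem and isolation in planar graphs. \emph{Inf. Comput.}, 2012.
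\bibitem{Thorup04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 2004.
\end{thebibliography}

\end{document}
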